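\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\surp}{\operatorname{sp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\mst}{w_{MSF}}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}

\title{MaxCut Close to the Edwards-Erdős Bound\\ Without Large Cliques}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{surplus} of a graph with $m$ edges is the amount by which its maximum cut exceeds $\frac m2$. The classical lower bounds on the surplus are attained by odd cliques, and the parameterized algorithms above these bounds exploit that nearly tight instances are built from cliques. We determine how far above the bounds large cliques remain unavoidable. By a theorem of Yip [arXiv, 2026], a dense simple graph on $n$ vertices with surplus at most $n^{5/4-\eps}$ has a clique of polynomial size. We show that $\frac54$ is the exact threshold: there are dense simple graphs with least eigenvalue at least $-n^{1/4+\eps}$, and hence surplus at most $n^{5/4+\eps}$, whose cliques and independent sets all have size $O(\log n)$. In multigraphs, large cliques disappear much earlier. We construct multigraphs with clique number $O(\log^2 n)$ whose surplus is within a polylogarithmic factor of the Poljak-Turzík bound. The second construction also shows that the Lovász theta function can exceed the independence number by a factor $\Omega(n/\log^3 n)$, which is optimal up to a factor $O(\log n)$.
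\end{abstract}

\section{Introduction}
The \textsc{MaxCut} problem asks for the largest size $\mu(G)$ of a cut in a graph $G$. A random cut contains half of the $m$ edges in expectation, so the quantity of interest is the \emph{surplus} $\surp(G)=\mu(G)-\frac m2$. Edwards~\cite{Edw73,Edw75} proved that the surplus is always $\Omega(\sqrt m)$, and that it is at least $\frac{n-1}{4}$ in a connected graph on $n$ vertices. The second statement is known as the Edwards-Erdős bound. It has the following extension to weighted graphs, and thus to multigraphs.

\begin{theorem}[Poljak-Turzík bound~\cite{PT86}]\label{thm:PT}
Every graph $G$ with positive edge weights has $\surp(G)\ge\frac{\mst(G)}4$, where $\mst(G)$ is the weight of a minimum spanning forest.
\end{theorem}

Whether these bounds can be beaten by an additive term $k$ is fixed-parameter tractable. This was shown for simple graphs by Crowston, Jones and Mnich~\cite{CJM15}, and for multigraphs by Lill, Petrova and Weber~\cite{LPW24}. Both algorithms rest on the same structural fact: if the bound cannot be beaten, then after deleting $O(k)$ vertices every block is a clique. Are cliques also responsible when the surplus exceeds the bound by a polylogarithmic or a polynomial factor? Equivalently, how much more surplus is guaranteed once large cliques are excluded?

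For simple graphs this question goes back to Erdős and Lovász. Alon~\cite{Alon96} settled it for triangle-free graphs, and Alon, Bollobás, Krivelevich and Sudakov~\cite{ABKS03} conjectured that forbidding any fixed clique pushes the surplus beyond $m^{3/4}$, the order of magnitude in a dense random graph. Following work of Balla, Hambardzumyan and Tomon~\cite{BHT26} on surplus $O(\sqrt m)$, it was shown in 2025 that large cliques persist over a polynomial range.

\begin{theorem}[Jin, Milojević, Tomon, Zhang~\cite{JMTZ25}]\label{thm:JMTZ}
For every $\delta>0$ there is an $\eps>0$ such that, for large $m$, every simple graph with $m$ edges and surplus less than $m^{1/2+\eps}$ has a clique of size at least $m^{1/2-\delta}$.
\end{theorem}

For a fixed forbidden clique, the guaranteed surplus has since been raised to $m^{0.55-o(1)}$ by Janzer, Tomon and Yip~\cite{JTY26} and to $m^{0.614-o(1)}$ by Yip~\cite{Yip26}. In dense graphs the structure theory reaches up to $n^{5/4}$, which corresponds to $m^{5/8}$; see also~\cite{JTY26,XZ26}.

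\begin{theorem}[Yip~\cite{Yip26}]\label{thm:Yip}
For every $\gamma\in(0,\frac54)$ there is an $\alpha>0$ such that, for large $n$, every simple graph on $n$ vertices with surplus at most $n^\gamma$ can be turned into a disjoint union of cliques by adding and deleting at most $n^{2-\alpha}$ edges.
\end{theorem}

The equiangular lines of de Caen~\cite{dC00} give graphs of surplus $O(n^{5/4})$ that are far from all disjoint unions of cliques. These graphs still contain cliques of size $\Omega(\sqrt n)$, so they leave open whether large cliques are forced beyond $n^{5/4}$. We show that they are not. We also show that Theorem~\ref{thm:JMTZ} has no analogue for multigraphs, even within a polylogarithmic factor of Theorem~\ref{thm:PT}.

\subsection{Results}
Our first result gives Ramsey graphs whose surplus is far below that of a random graph.

\begin{theorem}\label{thm:simple}
For every $\eps>0$ there is a constant $C$ such that for all large $n$ there is a simple graph $G$ with $n$ vertices and at least $\frac{n^2}5$ edges that has no clique or independent set of size larger than $C\log n$, and that satisfies
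\[\lmin(G)\ge-n^{1/4+\eps}\qquad\text{and}\qquad\surp(G)\le n^{5/4+\eps}.\]
\end{theorem}

The order $\log n$ is best possible by Ramsey's theorem, and both exponents are best possible by Theorem~\ref{thm:Yip}. The guaranteed clique size thus drops from polynomial to logarithmic at a single exponent.

\begin{corollary}\label{cor:threshold}
Fix $\gamma>0$ and consider simple graphs with $n$ vertices, at least $\frac{n^2}{5}$ edges, and surplus at most $n^\gamma$, where $n$ is large. If $\gamma<\frac54$, all of them have clique number $n^{\Omega(1)}$. If $\gamma>\frac54$, some of them have clique number $O(\log n)$.
\end{corollary}

Theorem~\ref{thm:simple} also explains the barrier at the exponent $\frac58$ that Yip~\cite{Yip26} observes for his method: in any lower bound $c(r)\,m^{5/8+\eps}$ on the surplus of $K_r$-free graphs, the factor $c(r)$ must be exponentially small in $r$. Since our cliques are not of bounded size, we do not determine the exponent for fixed $r$.

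For multigraphs the corresponding exponent is $\frac12$ instead of $\frac58$.

\begin{theorem}\label{thm:multi}
\leavevmode
\begin{enumerate}
\item[(a)] For all large $n$ there is a multigraph $G$ with $n$ vertices, $m\ge\frac{n^2}4$ edges and clique number $O(\log^2n)$ such that $\surp(G)=O(\sqrt m\log^3n)$ and $\surp(G)=O(\mst(G)\log^4n)$.
\item[(b)] There is an absolute constant $C$ such that for every $r\ge C$ there are $K_r$-free multigraphs with an arbitrarily large number $m$ of edges and surplus at most $m^{1/2+C\log r/\sqrt r}$.
\end{enumerate}
\end{theorem}

The construction behind Theorem~\ref{thm:multi} has two consequences outside of \textsc{MaxCut}. The first concerns the Lovász theta function $\vartheta$~\cite{Lov79}, which bounds the independence number $\alpha$ from above. The second concerns a question of Erdős. A set of nonzero vectors is \emph{$k$-nearly orthogonal} if any $k+1$ of them include an orthogonal pair.

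\begin{theorem}\label{thm:theta}
\leavevmode
\begin{enumerate}
\item[(a)] For all large $n$ there is a simple graph $H$ on $n$ vertices with $\alpha(H)=O(\log^2n)$ and $\vartheta(H)=\Omega(n/\log n)$.
\item[(b)] For all large $k$ and all $d\ge k$ there is a $k$-nearly orthogonal set of size $d^{\Omega(\sqrt k/\log k)}$ in $\R^d$.
\end{enumerate}
\end{theorem}

The largest earlier ratio $\vartheta/\alpha$ we are aware of is $n/2^{O(\sqrt{\log n})}$, due to Feige~\cite{Fei97}. Feige, Langberg and Schechtman~\cite{FLS04} obtained a gap of $n/\operatorname{polylog}n$ for the vector chromatic number, a weaker relaxation in which inner products are bounded rather than prescribed. The ratio $\vartheta/\alpha$ is always $O(n/\log^2n)$, because $\vartheta(H)\le\chi(\overline H)$ and Erdős~\cite{Erd67} proved this bound for the ratio of chromatic number to clique number. In part~(b), the best earlier bound we are aware of is $d^{\Omega(\log k/\log\log k)}$, due to Alon and Szegedy~\cite{AS99}.

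\subsection{Construction Overview}
Both constructions have two stages. We first build a large host structure from a Gram matrix, which bounds the least eigenvalue, and we prove that every set of vertices that is not too small contains many non-adjacent pairs. We then pass to a random sample of the vertices. This preserves the eigenvalue bound, and it destroys all large cliques by the container argument of Kleitman and Winston~\cite{KW82}.

For simple graphs we start, as de Caen does, from the mutually unbiased bases associated with Kerdock codes~\cite{CCKS97}. The signs of their inner products define a graph with the desired least eigenvalue, but this graph is explicit, and spectral methods say little about its small subsets. Our main technical contribution is a way to randomize it. We color the pairs of vertices with $n^{O(\eps)}$ colors so that the signs in \emph{each color class separately} form a Gram matrix with a small diagonal. Every vertex may then flip its sign independently in every color, and the eigenvalue bound only deteriorates by the number of colors. This resembles the random choices inside the lines of a geometry used by Conlon~\cite{Con17}. An algebraic argument in characteristic two shows that small sets of vertices see many colors, unless they are concentrated in a single basis. They therefore receive enough randomness for a union bound.

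For multigraphs the vertices are $\pm1$-vectors, and the multiplicity of an edge is a squared inner product. Random tensor products of such vectors are used as in~\cite{Fei97,AS99}; see Balla~\cite{Bal24} for related applications. Those works rely on a bound for the size of a set with no orthogonal pair. We instead count the orthogonal pairs in a set by hypercontractivity, in the spirit of Klartag and Regev~\cite{KR11}. Containers have been applied to nearly orthogonal sets over finite fields in~\cite{HMMW25}.

\section{Preliminaries}
We view a multigraph as a simple graph with positive integer edge weights, and write $m$ for the total weight. A \emph{clique} is a set of pairwise adjacent vertices, whatever the weights are. We write $\lmin(M)$ for the least eigenvalue of a real symmetric matrix $M$, and $\lmin(G)$ for that of the weighted adjacency matrix $A$ of $G$. The least eigenvalue does not decrease when we pass to a principal submatrix. The all-ones matrix is denoted by $J$, and logarithms are natural.

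The cut described by $x\in\{\pm1\}^n$ has weight $\frac m2-\frac14x^TAx$. This gives a well-known bound.

\begin{observation}\label{obs:eig}
Every multigraph $G$ on $n$ vertices has $\surp(G)\le\frac n4|\lmin(G)|$.
\end{observation}

\begin{definition}[Sign Matrix]
The \emph{sign matrix} of a simple graph is $S=2A-J+I$. Its entries are $1$ on edges, $-1$ on non-edges, and $0$ on the diagonal.
\end{definition}

\begin{definition}[Locally Dense]
A simple graph on $N$ vertices is \emph{$(\beta,\delta)$-dense} if every set $U$ of at least $\beta N$ vertices contains at least $\delta|U|^2$ ordered pairs of adjacent vertices.
\end{definition}

We use the Kleitman-Winston argument in the following form. A proof is given in Appendix~\ref{app:container}.

\begin{lemma}\label{lem:container}
Let $H$ be a $(\beta,\delta)$-dense graph on $N$ vertices, where $0<\beta\le\frac12$ and $\delta>0$, and suppose that $L:=1+\frac1\delta\log\frac1\beta$ is at most $\beta N$. For $r\ge L$, the probability that $r$ independent uniformly random vertices span no edge is at most $2^r(2\beta)^{r-L}$.
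\end{lemma}

We also need two standard inequalities. The \emph{Hanson-Wright inequality}~\cite{RV13} states that there is an absolute constant $c_0>0$ such that a vector $\phi$ of independent uniform signs and a real matrix $M$ with zero diagonal satisfy
\begin{equation}\label{eq:HW}
\Pr\big[|\phi^TM\phi|>t\big]\le2\exp\Big(-c_0\min\Big\{\frac{t^2}{\|M\|_F^2},\frac t{\|M\|}\Big\}\Big).
\end{equation}
Here $\|M\|_F$ is the Frobenius norm and $\|M\|$ the operator norm. The \emph{hypercontractive inequality}~\cite[Ch.~9]{OD14} states that for $f:\{\pm1\}^D\to\R$ and $0\le\rho\le1$, with norms and Fourier coefficients taken with respect to the uniform distribution,
\begin{equation}\label{eq:hyper}
\sum_{T\subseteq[D]}\rho^{|T|}\hat f(T)^2\le\|f\|_{1+\rho}^2.
\end{equation}

\section{Randomizing the Kerdock Construction}
In this section we build the host graph for Theorem~\ref{thm:simple}.

\begin{lemma}\label{lem:host}
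For every $\eps\in(0,\frac14)$ there is a $\delta>0$ such that for all large odd $k$ there is a simple graph $G$ on $N=4^k$ vertices with the following properties. Its sign matrix $S$ has $\lmin(S)\ge-N^{1/4+\eps}$, and both $G$ and its complement are $(N^{\eps-1},\delta)$-dense.
\end{lemma}

Let $k$ be odd, let $F$ be the field with $q=2^k$ elements, and let $\Tr:F\to\F_2$ be the trace. Recall that $\Tr(u^2)=\Tr(u)$, that $\Tr(1)=1$, and that the bilinear form $\Tr(uv)$ is nondegenerate. Subspaces of $F$ are taken over $\F_2$, and orthogonality refers to this form. A subspace $W$ is \emph{isotropic} if $W\subseteq W^\perp$. In that case $\Tr(w)=\Tr(w^2)=0$ for all $w\in W$, so $1\in W^\perp$.

Our vertex set is $V=F^2$. A \emph{fiber} is the set of all vertices with a given first coordinate. For vertices $x=(a,b)$ and $y=(a',b')$ in different fibers we define their \emph{slope} as
\[s(x,y)=\frac{b+b'+a'(a+a')}{(a+a')^2}.\]
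Given an isotropic subspace $W$, the \emph{color} of this pair is the coset $c(x,y)=s(x,y)+W^\perp$. There are $|W|$ colors. Since $s(y,x)=s(x,y)+1$, we have $c(x,y)=c(y,x)$.

We need two properties of this coloring. The first is that signs can be flipped freely in each color.

\begin{lemma}\label{lem:switch}
Let $W$ be isotropic. There are signs $\sigma(x,y)=\sigma(y,x)\in\{\pm1\}$ such that for every function $\phi:V\times(F/W^\perp)\to\{\pm1\}$, the $V\times V$ matrix
\[S_\phi(x,y)=\begin{cases}\sigma(x,y)\,\phi(x,c(x,y))\,\phi(y,c(x,y))&\text{if $x,y$ lie in different fibers,}\\0&\text{otherwise}\end{cases}\]
has $\lmin(S_\phi)\ge-|W|\sqrt{2q}$.
\end{lemma}

The second property is that sets which are spread over the fibers see many colors. Given $U\subseteq V$ and $\eta>0$, we call an ordered pair $(x,y)\in U^2$ of vertices in different fibers \emph{crowded} if more than $|U|^{1-\eta}$ vertices $y'\in U$ satisfy $c(x,y')=c(x,y)$.

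\begin{lemma}\label{lem:colors}
For every $\eps\in(0,\frac14)$ there are $\eta\in(0,\frac14)$ and $r_0$ such that for all large odd $k$ there is an isotropic subspace $W$ with $|W|\le q^\eps$ and the following property. If $U\subseteq V$ has size $r\ge r_0$ and has at most $\eta r$ vertices in every fiber, then $U$ contains at most $\frac{r^2}8$ crowded pairs.
\end{lemma}

We derive Lemma~\ref{lem:host} from these two lemmas before proving them.

\begin{proof}[Proof of Lemma~\ref{lem:host}]
Take $\eta$ and $W$ from Lemma~\ref{lem:colors}, and set $\delta=\frac{\eta^2}5$ and $r=\lceil N^\eps\rceil$.

Inside the fibers we use a symmetric $q\times q$ matrix $R$ with zero diagonal and all other entries $\pm1$. We require that $\|R\|=O(\sqrt q)$, and that $|\sum_{u,v\in B}R(u,v)|\le\frac12|B|^2$ for every index set $B$ with $|B|\ge32\log q$. A random matrix has both properties with high probability. The first is standard~\cite{FK81}. The second follows by a union bound, since by Hoeffding's inequality it fails for a given $B$ with probability at most $2e^{-|B|^2/16}$. We fix such an $R$.

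Choose $\phi$ uniformly at random. Let $S$ be the sum of $S_\phi$ and the block diagonal matrix that has a copy of $R$ on each fiber, and let $G$ be the graph with sign matrix $S$. By Lemma~\ref{lem:switch}, for large $k$ we have
\[\lmin(S)\ge-q^\eps\sqrt{2q}-O(\sqrt q)\ge-N^{1/4+\eps}.\]
We show that with positive probability every set $U$ of exactly $r$ vertices contains at least $\delta r^2$ ordered pairs of each sign. We distinguish two cases.
\begin{itemize}
\item Some fiber meets $U$ in a set $B$ with $|B|>\eta r$. By the choice of $R$, the number of ordered pairs of each sign in $B$ is at least $\frac12\big(|B|(|B|-1)-\frac12|B|^2\big)\ge\frac15|B|^2\ge\delta r^2$.

\item Every fiber contains at most $\eta r$ vertices of $U$. Call $(x,y)\in U^2$ \emph{good} if $x$ and $y$ lie in different fibers and neither $(x,y)$ nor $(y,x)$ is crowded. By Lemma~\ref{lem:colors} there are at least $(1-\eta-\frac14)r^2\ge\frac{r^2}2$ good pairs.

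The sum of $S(x,y)$ over the good pairs equals $\phi^TM\phi$, where $M$ is indexed by $V\times(F/W^\perp)$ and each good pair $(x,y)$ of color $c$ contributes the entry $\sigma(x,y)$ in position $((x,c),(y,c))$. The matrix $M$ is symmetric, has zero diagonal, and satisfies $\|M\|_F^2\le r^2$. As good pairs are not crowded, each row has at most $r^{1-\eta}$ nonzero entries, so $\|M\|\le r^{1-\eta}$. By~\eqref{eq:HW},
\[\Pr\Big[|\phi^TM\phi|>\frac{r^2}4\Big]\le2\exp\Big(-\frac{c_0}{16}r^{1+\eta}\Big).\]
Outside of this event there are at least $\frac{r^2}8\ge\delta r^2$ good pairs of each sign.
\end{itemize}
There are at most $N^r$ sets $U$, and $r^\eta/\log N\to\infty$, so some $\phi$ works for all of them. Finally, if $|U|\ge r$, averaging over the $r$-subsets of $U$ shows that $U$ has at least $\delta r^2\frac{|U|(|U|-1)}{r(r-1)}\ge\delta|U|^2$ ordered pairs of each sign.
\end{proof}

To prove Lemma~\ref{lem:switch} we use a whole family of Kerdock systems, indexed by a shift $v\in F$. Summing their Gram matrices over a coset of $W$ isolates one color.

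\begin{proof}[Proof of Lemma~\ref{lem:switch}]
Write $\psi(u)=(-1)^{\Tr(u)}$. The field $F$ has a basis over $\F_2$ in which $\Tr(uv)$ is the standard dot product~\cite{SL80}. Let $\zeta(u)=\ii^{|u|}$, where $|u|$ is the Hamming weight of $u$ in this basis. Then
\begin{equation}\label{eq:zeta}
\zeta(u+v)=\zeta(u)\zeta(v)\psi(uv)\qquad\text{and}\qquad\Gamma:=\sum_{u\in F}\zeta(u)=(1+\ii)^k.
\end{equation}
It follows that $\sum_u\zeta(u)\psi(uz)=\Gamma\,\overline{\zeta(z)}$ for every $z\in F$. Since $k$ is odd, this number has real part $\pm\sqrt{q/2}$.

For a vertex $x=(a,b)$ and a shift $v\in F$, define $f_{x,v}\in\mathbb C^F$ by
\[f_{x,v}(u)=\zeta(a^2u+v)\,\psi(bu).\]
If $x$ and $y$ lie in the same fiber, then $\langle f_{x,v},f_{y,v}\rangle$ equals $q$ for $x=y$ and $0$ otherwise. Now let $y=(a',b')$ lie in a different fiber, and put $d=(a+a')^2=a^2+a'^2$. Using~\eqref{eq:zeta} and $\psi(da'^2u^2)=\psi(a'(a+a')u)$, we get
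\[f_{x,v}(u)\overline{f_{y,v}(u)}=\zeta(du)\,\psi\big(du(a'^2u+v)+(b+b')u\big)=\zeta(du)\,\psi\big(du\,(s(x,y)+v)\big).\]
Summing over $u$ yields
\begin{equation}\label{eq:inner}
\langle f_{x,v},f_{y,v}\rangle=\Gamma\,\overline{\zeta(s(x,y)+v)}.
\end{equation}

As $W$ is isotropic, \eqref{eq:zeta} shows that $\zeta$ restricts to a character of $W$. Hence there is a $\tau\in F$ with $\zeta(w)=\psi(\tau w)$ for all $w\in W$, and
\begin{equation}\label{eq:coset}
\sum_{w\in W}\overline{\zeta(z+w)}=\overline{\zeta(z)}\sum_{w\in W}\psi((z+\tau)w)=\begin{cases}|W|\,\overline{\zeta(z)}&\text{if }z+\tau\in W^\perp,\\0&\text{otherwise.}\end{cases}
\end{equation}
For each color $c$ fix an element $v_c$ of the coset $c+\tau$. Let $g_x$ be the concatenation of the $|W|^2$ vectors $\phi(x,c)f_{x,v_c+w}$, where $c$ ranges over the colors and $w$ over $W$. Then $\langle g_x,g_x\rangle=|W|^2q$, and distinct vertices of one fiber receive orthogonal vectors. For $x,y$ in different fibers, \eqref{eq:inner} and~\eqref{eq:coset} show that only the color $c=c(x,y)$ contributes, and
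\[\langle g_x,g_y\rangle=|W|\,\Gamma\,\overline{\zeta(s(x,y)+v_c)}\;\phi(x,c)\,\phi(y,c).\]
Let $\sigma(x,y)$ be the sign of the real part of $\Gamma\,\overline{\zeta(s(x,y)+v_c)}$. It does not depend on $\phi$. The real part of the Gram matrix of the vectors $g_x$ is then
\[|W|\sqrt{q/2}\cdot\big(S_\phi+|W|\sqrt{2q}\,I\big).\]
The real part of a Gram matrix is symmetric and positive semidefinite. This gives both the symmetry of $\sigma$ and the eigenvalue bound.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:colors}]
Set $h=\lceil7/\eps\rceil$, $p=8^{-h}$, and $\eta=p/(8h^22^h)$. Implied constants in this proof depend only on $h$.

A \emph{configuration} consists of vertices $x_1,\dots,x_h$ and $y_0,\dots,y_h$ such that no $x_i$ shares a fiber with any $y_j$. Its \emph{differences} are the $h^2$ elements $s(x_i,y_j)+s(x_i,y_0)$ with $i,j\in[h]$. It is \emph{free} if its differences together with $1$ are linearly independent over $\F_2$. We use two claims, whose proofs follow this one.

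\begin{claim}\label{cl:subspace}
For large odd $k$ there is an isotropic subspace $W$ with $|W|\le q^\eps$ such that no free configuration has all of its differences in $W^\perp$.
\end{claim}

\begin{claim}\label{cl:two}
Let $y_1,y_2,y_3$ lie in three different fibers, and let $e_2,e_3\in F$. At most two vertices $x$ outside of these fibers satisfy $s(x,y_j)+s(x,y_1)=e_j$ for both $j\in\{2,3\}$.
\end{claim}

Take $W$ from Claim~\ref{cl:subspace}. Suppose that $U$ is as in the lemma but has more than $\frac{r^2}8$ crowded pairs. We find a configuration that contradicts the choice of $W$.

\paragraph{Choosing $x_1,\dots,x_h$.} Pick these vertices from $U$ independently and uniformly, and write $x_i=(a_i,b_i)$. Let $Y$ be the set of all $y\in U$ such that $(x_i,y)$ is crowded for every $i$. By convexity $\mathbb E|Y|\ge pr$, so $|Y|\ge\frac{pr}2$ holds with probability at least $\frac p2$. The probability that two of the $a_i$ coincide is at most $h^2\eta\le\frac p8$.

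For a nonempty set $P\subseteq[h]$ and a vertex $y$ outside the fibers of $x_1,\dots,x_h$, let
\[s_P(y)=\sum_{i\in P}s(x_i,y).\]
A \emph{collision} is a tuple $(P,y_1,y_2,y_3)$, where $y_1,y_2,y_3\in U$ lie in three different fibers that contain no $x_i$, and $s_P(y_1)=s_P(y_2)=s_P(y_3)$. Fix a tuple, an index $i\in P$, and all $x_{i'}$ with $i'\ne i$. By Claim~\ref{cl:two}, at most two choices of $x_i$ make the tuple a collision. The expected number of collisions is thus at most $2^hr^3\cdot\frac2r$. By Markov's inequality, it exceeds $2^{h+4}r^2/p$ with probability at most $\frac p8$.

Since $\frac p2>\frac p8+\frac p8$, we can fix $x_1,\dots,x_h$ such that the $a_i$ are distinct, $|Y|\ge\frac{pr}2$, and there are $O(r^2)$ collisions.

\paragraph{Cleaning up $Y$.} On the fiber with first coordinate $a$, the function $s_P$ is affine in the second coordinate, with leading coefficient $\big(\sum_{i\in P}\frac1{a+a_i}\big)^2$. As the $a_i$ are distinct, this sum is a nonzero rational function of $a$ with fewer than $h$ zeros. We delete from $Y$ all fibers on which it vanishes for some $P$. This removes at most $h2^h\eta r\le\frac{pr}4$ vertices.

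Now each $s_P$ is injective on every fiber that meets $Y$. If $s_P$ takes the same value on $t$ vertices of $Y$, these therefore lie in different fibers and give $t(t-1)(t-2)$ collisions. Hence
\begin{equation}\label{eq:level}
\text{each $s_P$ takes each value on at most $O(r^{2/3})$ vertices of $Y$.}
\end{equation}
For each $i$, the crowded pairs $(x_i,y)$ use at most $r^\eta$ colors. So there is a set $Y'\subseteq Y$ of size at least $\frac p4r^{1-\eta h}\ge\frac p4r^{5/6}$ on which each of the functions $c(x_i,\cdot)$ is constant.

\paragraph{Choosing $y_0,\dots,y_h$.} Let $y_0\in Y'$ be arbitrary. Suppose that $y_0,\dots,y_{j-1}$ have been chosen, and let $\Lambda$ be the span of $1$ and the differences obtained so far. We pick $y_j\in Y'$ such that $s_P(y_j)+s_P(y_0)\notin\Lambda$ for all nonempty $P\subseteq[h]$. Since $|\Lambda|\le2^{h^2+1}$, this excludes only $O(r^{2/3})$ vertices by~\eqref{eq:level}, so it is possible if $r_0$ is large. The condition says precisely that the $h$ new differences are linearly independent modulo $\Lambda$.

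We end up with a free configuration. Its differences lie in $W^\perp$ because $c(x_i,y_j)=c(x_i,y_0)$ for all $i,j$. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:subspace}]
Let $F_0$ be the kernel of the trace. As $\Tr(1)=1$, we have an orthogonal decomposition $F=F_0\oplus\F_2$, and $\Tr(uv)$ is a nondegenerate alternating form on $F_0$. Fix an isotropic subspace $W_0\subseteq F_0$ of dimension $\ell=\lfloor\eps k\rfloor$. Let $g$ be a uniformly random isometry of $F_0$, and put $W=g^{-1}W_0$.

Consider a free configuration. The projections $z_1,\dots,z_{h^2}$ of its differences to $F_0$ are linearly independent, and the differences lie in $W^\perp$ if and only if all $gz_i$ lie in $W_0^\perp$. Condition on $gz_1,\dots,gz_{i-1}$. By Witt's extension theorem, $gz_i$ is uniform among the vectors of $F_0$ that lie outside the span of these $i-1$ vectors and have the prescribed pairings with them. For large $k$ there are at least $2^{k-i}-2^{i-1}\ge2^{k-1-h^2}$ such vectors, while $|W_0^\perp\cap F_0|=2^{k-1-\ell}$. Thus all differences lie in $W^\perp$ with probability at most
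\[2^{-(\ell-h^2)h^2}\le2^{-7hk+2h^4}.\]
There are at most $q^{2(2h+1)}\le2^{6hk}$ configurations, so a union bound completes the proof.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:two}]
Write $y_j=(a_j,b_j)$, and set $e_1=0$. If $x=(a,b)$ is a solution and $t=s(x,y_1)$, then
\[b+b_j+aa_j+a_j^2=(t+e_j)(a^2+a_j^2)\qquad\text{for }j\in\{1,2,3\}.\]
As the $a_j$ are distinct, their Vandermonde matrix is invertible. So there are $\lambda_1,\lambda_2,\lambda_3\in F$ with $\sum_j\lambda_j=\sum_j\lambda_ja_j^2=0$ and $\sum_j\lambda_ja_j=1$. Taking this linear combination of the three equations eliminates $b$ and $t$, and leaves
\[a+\sum_j\lambda_jb_j=a^2\sum_j\lambda_je_j+\sum_j\lambda_je_ja_j^2.\]
This is a nontrivial equation of degree at most two, so there are at most two values of $a$. For fixed $a$, the sum $s(x,y_1)+s(x,y_2)$ is affine in $b$ with leading coefficient $(a+a_1)^{-2}+(a+a_2)^{-2}\ne0$. Hence $a$ determines $b$.
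\end{proof}

\section{Forcing an Exact Inner Product}
Theorems~\ref{thm:multi} and~\ref{thm:theta} both come from the following lemma.

\begin{lemma}\label{lem:vectors}
Let $D$ be a sufficiently large multiple of $4$, and let $z$ be a multiple of $4$ with $|z|\le\sqrt D$. For all positive integers $t$ and $n\le e^{t\sqrt D/90}$ there are vectors $x_{i,j}\in\{\pm1\}^D$, for $i\in[n]$ and $j\in[t]$, such that every $D$-element subset of $[n]$ contains distinct $i,i'$ with $\langle x_{i,j},x_{i',j}\rangle=z$ for some $j$.
\end{lemma}

\begin{proof}
Let $s=\frac{\sqrt D}{30}$, and let $H$ be the simple graph on $\{\pm1\}^D$ in which two vectors are adjacent if their inner product is $z$.

\begin{claim}\label{cl:cube}
The graph $H$ is $\big(2e^{-s},\frac1{8\sqrt D}\big)$-dense.
\end{claim}

Given the claim, Lemma~\ref{lem:container} applies with $L\le1+8s\sqrt D\le\frac D2$. So $D$ independent random vectors span no edge of $H$ with probability at most $2^D(4e^{-s})^{D/2}\le e^{-sD/3}$. Choose all $x_{i,j}$ independently and uniformly. The expected number of $D$-element subsets that violate the conclusion is at most $\binom nDe^{-tsD/3}$, which is less than $1$ since $n\le e^{ts/3}$.
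\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:cube}]
Consider a set of density at least $2e^{-s}$ in the cube. Split it by the parity of the number of entries $-1$, and let $U$ be the larger part. Then $U$ has density $\nu\ge e^{-s}$, and all inner products within $U$ are multiples of $4$. It suffices to show that $X=\langle x,y\rangle$, for independent uniform $x,y\in U$, equals $z$ with probability at least $\frac1{2\sqrt D}$. As $X-z$ is a multiple of $4$,
\begin{equation}\label{eq:inversion}
\Pr[X=z]=\frac2\pi\int_{-\pi/4}^{\pi/4}e^{-\ii\theta z}\,\mathbb E\big[e^{\ii\theta X}\big]\,d\theta.
\end{equation}
Let $f=1_U/\nu$. Expanding $e^{\ii\theta\langle x,y\rangle}=\prod_j(\cos\theta+\ii x_jy_j\sin\theta)$ gives
\[\mathbb E\big[e^{\ii\theta X}\big]=\cos^D\theta\,\Big(1+\sum_{T\ne\emptyset}(\ii\tan\theta)^{|T|}\hat f(T)^2\Big).\]
We apply~\eqref{eq:hyper} with $\rho=|\tan\theta|\le\frac4\pi|\theta|\le1$. Since $\|f\|_{1+\rho}^2=\nu^{-2\rho/(1+\rho)}\le e^{3s|\theta|}$, the sum over $T\ne\emptyset$ has absolute value at most $e^{3s|\theta|}-1$. Using $\cos\theta\le e^{-\theta^2/2}$, its contribution to the integral in~\eqref{eq:inversion} has absolute value at most
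\[\frac1{\sqrt D}\int_\R e^{-u^2/2}\big(e^{|u|/10}-1\big)\,du<\frac{0.22}{\sqrt D}.\]
Since $\cos(\theta z)\ge1-\frac{D\theta^2}2$, the remaining term contributes at least
\[\int_{-\pi/4}^{\pi/4}\cos^D\theta\,d\theta-\frac D2\int_\R\theta^2e^{-D\theta^2/2}\,d\theta=\frac{\sqrt{2\pi}-o(1)}{\sqrt D}-\frac{\sqrt{2\pi}}{2\sqrt D}>\frac{1.22}{\sqrt D}\]
for large $D$. Thus $\Pr[X=z]\ge\frac2{\pi\sqrt D}\ge\frac1{2\sqrt D}$.
\end{proof}

\section{Conclusion}
We now obtain the results for simple graphs by sampling from the graph of Lemma~\ref{lem:host}.

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
We may assume $\eps<\frac12$. Choose $\xi\in(0,\frac14)$ so small that $\frac{1/4+\xi}{1-3\xi}<\frac14+\eps$. Let $k$ be the least odd integer for which $N=4^k$ satisfies $N^{1-3\xi}\ge n$, so that $N=O(n^{1/(1-3\xi)})$. Let $G_0$ be the graph given by Lemma~\ref{lem:host} with $\xi$ in place of $\eps$.

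We apply Lemma~\ref{lem:container} to $G_0$ and to its complement, with $\beta=N^{\xi-1}$. Here $L=O(\log N)$, and we take $r=\lceil L/\xi\rceil=O(\log n)$. The probability in the lemma is at most $4^r\beta^{(1-\xi)r}\le(4N^{2\xi-1})^r$. So $G_0$ has at most $2(4N^{2\xi})^r$ cliques and independent sets of size $r$. A uniformly random set of $n$ vertices contains any one of them with probability at most $(n/N)^r\le N^{-3\xi r}$. As $2(4N^{-\xi})^r<1$, some induced subgraph $G$ on $n$ vertices contains none of them.

The sign matrix $S$ of $G$ has $\lmin(S)\ge-\lambda$, where $\lambda=N^{1/4+\xi}=o(n^{1/4+\eps})$. The adjacency matrix is $A=\frac12(S+J-I)$, so $\lmin(G)\ge-\frac{\lambda+1}2$, and Observation~\ref{obs:eig} bounds the surplus. Summing the entries of $A$ shows that $G$ has at least $\frac14(n^2-(\lambda+1)n)\ge\frac{n^2}5$ edges.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
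The case $\gamma>\frac54$ is Theorem~\ref{thm:simple}. For $\gamma<\frac54$ we apply Theorem~\ref{thm:Yip}, where we may assume $\alpha\le1$. The resulting union of cliques has at least $\frac{n^2}6$ edges, so one of its cliques has at least $\frac n3$ vertices. In the original graph these vertices span at most $n^{2-\alpha}$ non-edges. By Turán's theorem they contain a clique of size $\Omega(n^\alpha)$.
\end{proof}

The remaining results follow from Lemma~\ref{lem:vectors}.

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Apply Lemma~\ref{lem:vectors} with $z=0$, for parameters $D$ and $t$ that we choose below. Let $d=D^t$ and $v_i=x_{i,1}\otimes\dots\otimes x_{i,t}\in\{\pm1\}^d$. Since $\langle v_i,v_{i'}\rangle=\prod_j\langle x_{i,j},x_{i',j}\rangle$, any $D$ of the vectors $v_1,\dots,v_n$ include an orthogonal pair. Let $G$ be the multigraph on $[n]$ with $\langle v_i,v_{i'}\rangle^2$ edges between distinct $i$ and $i'$. It is $K_D$-free.

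The matrix $A+d^2I$ is the Gram matrix of the vectors $v_i\otimes v_i$. By Observation~\ref{obs:eig} we thus have $\surp(G)\le\frac14nd^2$. The Gram matrix of the $v_i$ has trace $nd$ and rank at most $d$, so the squares of its entries sum to at least $n^2d$. Assuming $n\ge2d$, we get $m\ge\frac12(n^2d-nd^2)\ge\frac14n^2d$. Vertices in different components have orthogonal vectors, so there are at most $d$ components and $\mst(G)\ge n-d\ge\frac n2$. Altogether,
\[\surp(G)\le\tfrac12d^{3/2}\sqrt m\qquad\text{and}\qquad\surp(G)\le\tfrac12d^2\,\mst(G).\]

For (a), let $t=1$ and let $D$ be the least multiple of $4$ that is at least $(90\log n)^2$. For (b), let $D$ be the largest multiple of $4$ that is at most $r$, and let $t=\lceil90\log n/\sqrt D\rceil$. Then $d\le D\,n^{90\log D/\sqrt D}$. If $r$ is large and $n$ is large in terms of $r$, we have $n\ge2d$ and $d=m^{O(\log r/\sqrt r)}$.
\end{proof}

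\begin{proof}[Proof of Theorem~\ref{thm:theta}]
For (a), recall from~\cite{Lov79} that $\vartheta(H)$ is the maximum sum of entries of a positive semidefinite matrix that has trace $1$ and vanishes on the edges of $H$. Let $D$ be the least multiple of $4$ that is at least $(90\log n)^2$, and let $z_0$ be the largest multiple of $4$ that is at most $\sqrt D$. Lemma~\ref{lem:vectors} with $t=1$ and $z=-z_0$ gives vectors $x_1,\dots,x_n$. Join $i$ and $i'$ in $H$ if $\langle x_i,x_{i'}\rangle=-z_0$. Then $\alpha(H)<D$, and the matrix with entries
\[\frac{\langle x_i,x_{i'}\rangle+z_0}{n(D+z_0)}\]
shows that $\vartheta(H)\ge\frac{nz_0}{D+z_0}=\Omega(n/\log n)$.

For (b), let $D$ be the largest multiple of $4$ that is at most $k$, let $t=\lfloor\log d/\log D\rfloor\ge1$, and let $n=\lfloor e^{t\sqrt D/90}\rfloor=d^{\Omega(\sqrt k/\log k)}$. The vectors $v_1,\dots,v_n$ from the proof of Theorem~\ref{thm:multi} have dimension $D^t\le d$, and any $D$ of them include an orthogonal pair. Rescaling them makes them distinct.
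\end{proof}

\subsection{Open Problems}
We close with three questions.

\paragraph{A fixed forbidden clique.} The best exponent for the surplus that holds in $K_r$-free simple graphs for every fixed $r$ remains undetermined. Can it be as low as $\frac58$? Our randomization produces edges and non-edges in equal proportion, while a $K_r$-free graph with such a small surplus must be sparse.

\paragraph{The dependence on $r$ in multigraphs.} Can the term $\log r/\sqrt r$ in Theorem~\ref{thm:multi}(b) be replaced by $1/r$? This would follow from $k$-nearly orthogonal sets of $d^{\Omega(k)}$ vectors in $\{\pm1\}^d$. By Ramsey's theorem, no $k$-nearly orthogonal set has more than $d^{O(k)}$ vectors.

\paragraph{At the threshold.} Corollary~\ref{cor:threshold} does not cover $\gamma=\frac54$. Are there dense simple graphs with surplus $O(n^{5/4})$ and clique number $O(\log n)$? We lose a factor equal to the number of colors, and the union bound in Claim~\ref{cl:subspace} needs this number to be polynomial.

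\appendix
\section{Proof of Lemma~\ref{lem:container}}\label{app:container}
\begin{proof}
Fix an ordering of $V(H)$. Given a set $Z\subseteq V(H)$, start with $U=V(H)$ and $T=\emptyset$, and repeat the following step while $|U|\ge\beta N$. Let $v$ be the first vertex of maximum degree in $H[U]$. If $v\in Z$, add $v$ to $T$ and remove $v$ and its neighbors from $U$. Otherwise remove only $v$. Write $T(Z)$ and $U(Z)$ for the final sets.

We always have $|U(Z)|<\beta N$. Each addition to $T$ shrinks $U$ by a factor of at least $e^{\delta}$, so $|T(Z)|\le L$. The procedure makes the same decisions on input $T(Z)$ as on input $Z$, and therefore $U(Z)=U(T(Z))$. If $Z$ is independent, then $Z\subseteq T(Z)\cup U(Z)$.

Suppose that the random vertices $x_1,\dots,x_r$ span no edge, and apply the above to $Z=\{x_1,\dots,x_r\}$. We obtain a set $P\subseteq[r]$ with $|P|\le L$ such that, for $T=\{x_i:i\in P\}$, every $x_i$ with $i\notin P$ lies in $T\cup U(T)$. For fixed $P$, this set depends only on the $x_i$ with $i\in P$, and it has size at most $L+\beta N\le2\beta N$. The event for a given $P$ thus has probability at most $(2\beta)^{r-L}$. There are at most $2^r$ choices of $P$, and the lemma follows.
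\end{proof}

\end{document}
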